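\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\proof{{\medskip\noindent {\bf Proof. }}}
\def\longproof#1{{\medskip\noindent {\bf Proof #1. }}}
\def\qed{{\hfill $\square$ \bigskip}}
\def\sL{{\cal L}} \def\sE{{\cal E}}
\def\bE{{\mathbb E}} \def\bP{{\mathbb P}} \def\bR{{\mathbb R}} \def\bZ{{\mathbb Z}}
\def\la{\langle} \def\ra{\rangle}

\begin{document}

\title{Harmonic functions for perturbations of long range random walks on groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu$ be a symmetric probability measure generating a countable group $G$, and let
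\[
\sL^J f(x)=\sum_{y\in G}[f(y)-f(x)]J(x,y),
\]
where $J(x,y)$ is symmetric and comparable to $\mu(x^{-1}y)$. We prove that bounded harmonic functions of $\sL^J$ are constant if $-\log\mu^{*2n}(e)$ is $o(\log n\log\log n/\log\log\log n)$ along a subsequence. No regularity of $\mu$ is assumed. In particular, on a group of polynomial growth, a finite moment of any positive order is enough. An example on $\bZ$ shows that the condition is optimal up to the triple logarithm. We also show that on every infinite group the conclusion fails for some $\mu$. The main tool is an inequality between the heat semigroups of any two comparable symmetric kernels.
\end{abstract}

\section{Introduction}

In a disordered medium, the jump rates of a particle are often known only up to a bounded factor. One then compares the particle with a random walk whose rates are the same at every point. Fourier analysis and translation invariance are available for the walk but not for the particle. It is therefore useful to know which properties of the walk survive the comparison.

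We study this question for the Liouville property, which says that every bounded harmonic function is constant. Our operator is
\begin{equation}\label{op}
\sL^J f(x)=\sum_{y\in G}[f(y)-f(x)]J(x,y),
\end{equation}
where $G$ is a countable group, $J$ is symmetric, and $J(x,y)$ lies between two constant multiples of $\mu(x^{-1}y)$. Here $\mu$ is a symmetric probability measure, whose support may be infinite and as irregular as one likes.

We show that $\sL^J$ has the Liouville property whenever the return probability of the $\mu$-walk decays polynomially, or slightly faster, along some sequence of times. On $\bZ^d$, or on any group of polynomial growth, this covers every $\mu$ such that
\[
\sum_x|x|^\alpha\mu(x)<\infty\qquad\mbox{for some }\alpha>0.
\]
We also show that this is close to the truth. There is a measure on $\bZ$ with a finite moment of order $|x|^{\delta/\log\log|x|}$ for which the Liouville property is destroyed by a bounded perturbation.

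The case $J(x,y)=\mu(x^{-1}y)$ is classical. The Liouville property holds for every $\mu$ on an abelian group by Blackwell \cite{Bl} and Choquet-Deny \cite{CD}, and on a nilpotent group by Dynkin-Malyutov \cite{DM}. The groups on which it holds for every $\mu$ were determined by Frisch-Hartman-Tamuz-Vahidi Ferdowsi \cite{FHTV}. For recent work on changing one translation invariant walk into another, see \cite{FF} and \cite{Go}.

For variable coefficients, Lyons \cite{Ly} showed that the Liouville property of a graph can be lost under a bounded change of conductances, and Benjamini \cite{Be} gave an example of polynomial growth. Other instabilities, on groups, appear in \cite{BR}. Positive results come from the regularity theory of Nash \cite{N} and Moser \cite{Mo}. For finitely supported $\mu$ on a group of polynomial growth one can use the Harnack inequality of Delmotte \cite{De}. Bass-Kumagai \cite{BK} treat finite second moments on $\bZ^d$. For heavier tails, the results of \cite{BL}, \cite{MS} and \cite{CKW} require the kernel to be compatible with a doubling geometry at every scale.

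The work closest to ours is that of Chen-Kumagai-Saloff-Coste-Wang-Zheng \cite{CKSWZ}. They construct such a geometry on groups of polynomial growth when $\mu$ is built from regularly decaying measures on subgroups. As far as we know, two questions were open, already for $G=\bZ$: whether a moment of small positive order suffices without any regularity of $\mu$, and whether the Liouville property of \eqref{op} can fail at all. We answer both.

Our main tool is the inequality
\[
\la f,P^{J}_tg\ra\geq \la f,P^{J_0}_tg\ra^{\Lambda}
\]
for nonnegative unit vectors $f,g$ in $\ell^2$. It holds for the semigroups of any two symmetric kernels with bounded row sums that agree up to a factor $\Lambda$. It gives a lower bound on the probability of passing from one set to another, with no Poincar\'e inequality on balls and no chaining. We have not seen this inequality elsewhere, but its ingredients are known. The proof follows the entropic interpolation of the Schr\"odinger problem \cite{Le}, and the function $\cosh-1$ enters as it does in \cite{MPR}. The other estimates adapt Nash's energy and entropy arguments \cite{N}. Passing from return probabilities to a Nash inequality is as in \cite{Co} and \cite{PS}, and the embedding of $G$ in Hilbert space by heat kernels is similar to that of \cite{LP}. Our examples use the idea of \cite{Ly} and \cite{Be} that two comparable chains can be asymptotically singular. A related two-phase construction at small scales is in \cite{BBCK}.

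Section 2 contains the precise statements. Section 3 gives estimates that hold at most time scales, and Section 4 proves the comparison inequality. These are combined in Section 5 to prove the Liouville theorem. The examples are in Section 6.

\section{Statement of results}

Throughout, $G$ is a countable group with identity $e$, and $|A|$ is the cardinality of a set $A$. Norms $\|\cdot\|_p$ and the inner product $\la\cdot,\cdot\ra$ refer to counting measure. When $G$ is finitely generated, we fix a finite generating set, write $|x|$ for word length, and let $v(r)=|\{x:|x|\leq r\}|$. Positive constants are written $c_1,c_2,\dots$ and are numbered afresh in each proof.

\begin{assumption}\label{ass}
\
\begin{enumerate}[(a)]
\item $\mu$ is a probability measure on $G$ whose support generates $G$, and $\mu(x)=\mu(x^{-1})$ for all $x$.
\item $J(x,y)=J(y,x)$, and for some $\Lambda\geq1$,
\[
\Lambda^{-1}\mu(x^{-1}y)\leq J(x,y)\leq\Lambda\,\mu(x^{-1}y),\qquad x,y\in G.
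\]
\end{enumerate}
\end{assumption}

A bounded function $u$ is harmonic if $\sL^Ju=0$ on $G$. Equivalently, it is harmonic for the chain that steps from $x$ to $y$ with probability proportional to $J(x,y)$. We call $\mu$ \emph{stably Liouville} if, for every $J$ satisfying (b) with any $\Lambda$, all bounded harmonic functions are constant.

The following is the main theorem.

\begin{theorem}\label{main}
Suppose $\mu$ satisfies Assumption \ref{ass}(a) and
\begin{equation}\label{cond}
\liminf_{n\to\infty}\ \frac{-\log\mu^{*2n}(e)}{\log n}\cdot\frac{\log\log\log n}{\log\log n}=0.
\end{equation}
Then $\mu$ is stably Liouville.
\end{theorem}

For finitely generated $G$ and $\beta\in[0,1]$, we say that $\mu$ satisfies $(M_\beta)$ if for some $\delta>0$,
\[
\sum_{|x|\geq16}\mu(x)\exp\Big(\frac{\delta\log|x|}{(\log\log|x|)^\beta}\Big)<\infty.
\]
Thus $(M_0)$ says that $\mu$ has a finite moment of some positive order, and the condition weakens as $\beta$ increases.

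\begin{corollary}\label{cor}
Suppose $G$ has polynomial growth and $\mu$ satisfies Assumption \ref{ass}(a) and $(M_\beta)$ for some $\beta<1$. Then $\mu$ is stably Liouville.
\end{corollary}

The next theorem shows that $\beta=1$ is not allowed.

\begin{theorem}\label{exZ}
Let $G=\bZ$ and $\Lambda>1$. There exist $\mu$ and $J$ satisfying Assumption \ref{ass} with this $\Lambda$ such that $\mu$ satisfies $(M_1)$,
\[
\mu^{*2n}(0)\geq\exp(-c_1\log n\log\log n)\qquad\mbox{for all large }n,
\]
and $\sL^J$ has a non-constant bounded harmonic function.
\end{theorem}

\begin{theorem}\label{exG}
Let $G$ be any infinite countable group and $\Lambda>1$. There exist $\mu$ and $J$ satisfying Assumption \ref{ass} with this $\Lambda$ such that $\sL^J$ has a non-constant bounded harmonic function. If $G$ is finitely generated and $v(r)\geq\exp(c_1r^\gamma)$ for some $\gamma>0$ and all large $r$, then $\mu$ can be chosen with finite moments of every order less than $\gamma$.
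\end{theorem}

\begin{remark}
Suppose $G$ has either polynomial growth or at least stretched exponential growth. Grigorchuk's gap conjecture \cite{Gr} predicts that there are no other finitely generated groups. By Corollary \ref{cor} and Theorem \ref{exG}, $G$ has polynomial growth if and only if every $\mu$ satisfying Assumption \ref{ass}(a) and $(M_0)$ is stably Liouville.
\end{remark}

\begin{remark}
We do not know whether the factor $\log\log\log n$ can be removed from \eqref{cond}. In Theorem \ref{exG} the measure $\mu$ has infinite support, and we do not claim that the $\mu$-walk itself is Liouville. It automatically is when $G$ is abelian or nilpotent.
\end{remark}

\section{Some estimates}

For a symmetric nonnegative kernel $J$ with bounded row sums, $\sL^J$ is bounded on every $\ell^p$. Let $P^J_t=\exp(t\sL^J)$ and let $p^J_t(x,y)$ be its kernel, which is symmetric. Put
\[
\sE^J(f,g)=\frac12\sum_{x,y}[f(y)-f(x)][g(y)-g(x)]J(x,y)=-\la\sL^Jf,g\ra.
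\]
We write $(\bP^x,X_t)$ for the continuous time chain generated by $\sL^J$.

Assumption \ref{ass} is in force in this section. The superscript is dropped when the kernel is $\mu(x^{-1}y)$. Then $p_t(x,y)=\mu_t(x^{-1}y)$, where $\mu_t=e^{-t}\sum_nt^n\mu^{*n}/n!$. By the spectral theorem, $t\mapsto\mu_t(e)$ is non-increasing and convex. By the Cauchy-Schwarz inequality, $\mu_t(x)\leq\mu_t(e)$. Set
\[
V(t)=1/\mu_t(e).
\]
For $D\geq2$, we say that a time $T>0$ is \emph{$D$-regular} if
\begin{equation}\label{reg}
V(T)\leq(T/r)^DV(r),\qquad 0<r\leq T.
\end{equation}
The first lemma provides many regular times.

\begin{lemma}\label{many}
Let $n>0$ and $D\geq\max\{2,\,4n^{-1}\log V(e^n)\}$. The set of $\tau\in[n/2,n]$ for which $e^\tau$ is $D$-regular has Lebesgue measure at least $n/4$.
\end{lemma}

\proof
Let $w(\tau)=\log V(e^\tau)-D\tau$. Then $w(\tau)\geq-D\tau$ and $w'\geq-D$. The function $w_*(\tau)=\min_{\sigma\leq\tau}w(\sigma)$ is therefore finite, non-increasing and $D$-Lipschitz. It is locally constant on the open set $\{w>w_*\}$, and $e^\tau$ is $D$-regular exactly when $w(\tau)=w_*(\tau)$. Since $w_*(n/2)\geq-Dn/2$ and $w_*(n)\leq-3Dn/4$, the function $w_*$ drops by at least $Dn/4$ on $[n/2,n]$. The result follows.
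\qed

For the rest of this section $T$ is $D$-regular and $V=V(T)$. Define
\[
\psi=V\mu_T,\qquad B=\{\psi\geq7/8\},\qquad
\Gamma(z)=\frac12\sum_w[\psi(w)-\psi(z)]^2\mu(z^{-1}w).
\]
The set $B$ will serve as a ball and $\psi$ as a cut-off function. Note that $0\leq\psi\leq1$.

\begin{lemma}\label{cut}
\
\begin{enumerate}[(a)]
\item $\Gamma(z)\leq D/T$ for all $z$, and $\sum_z\Gamma(z)\leq DV/T$.
\item $|B|\leq2V$, and $p_T(z,w)\geq1/(2V)$ for $z,w\in B$.
\item For each $x\in G$ there is $C_x$, depending only on $x$ and $\mu$, such that $1-\psi(x)\leq C_xD/T$.
\end{enumerate}
\end{lemma}

\proof
Let $\phi_z=\sqrt V\,p_{T/2}(z,\cdot)$. These are unit vectors in $\ell^2$, and
\begin{equation}\label{emb}
\la\phi_z,\phi_w\ra=\psi(z^{-1}w),\qquad\|\phi_z-\phi_w\|_2^2=2[1-\psi(z^{-1}w)].
\end{equation}
Letting $r\uparrow T$ in \eqref{reg} gives $V'(T)/V(T)\leq D/T$. Since $\partial_t\mu_t(e)=\sum_h\mu(h)[\mu_t(h)-\mu_t(e)]$, this reads
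\begin{equation}\label{der}
\sum_h\mu(h)[1-\psi(h)]=-V\,\partial_t\mu_t(e)\big|_{t=T}\leq D/T.
\end{equation}

Now $|\psi(w)-\psi(z)|=|\la\phi_e,\phi_w-\phi_z\ra|\leq\|\phi_w-\phi_z\|_2$. So \eqref{emb} and \eqref{der} give the first part of (a). For the second part, convexity gives
\[
\sum_z\Gamma(z)=\sE(\psi,\psi)=-V^2\,\partial_t\mu_t(e)\big|_{t=2T}\leq-V^2\,\partial_t\mu_t(e)\big|_{t=T}\leq DV/T.
\]

The bound on $|B|$ holds because $\sum_z\psi(z)=V$. If $z,w\in B$, then $\phi_z$ and $\phi_w$ are within distance $1/2$ of $\phi_e$. Hence $\psi(z^{-1}w)\geq1/2$ by \eqref{emb}, which proves (b).

For (c), write $x=h_1\cdots h_m$ with $\mu(h_j)>0$. By \eqref{emb}, the triangle inequality and \eqref{der},
\[
\sqrt{1-\psi(x)}\leq\sum_j\sqrt{1-\psi(h_j)}\leq\sqrt{D/T}\,\sum_j\mu(h_j)^{-1/2}.
\]
\qed

Next we bound the perturbed heat kernel in $\ell^2$.

\begin{proposition}\label{nash}
For $x\in G$ and $0<s\leq T$,
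\[
\|p^J_s(x,\cdot)\|_2^2\leq\frac2V\Big(\frac{\Lambda DT}{s}\Big)^D.
\]
\end{proposition}

\proof
Let $f_t=p^J_t(x,\cdot)$ and $m(t)=\|f_t\|_2^2$, so that $m'(t)=-2\sE^J(f_t,f_t)\leq0$. We may suppose that $Vm(s)\geq2$. Then for $t\leq s$,
\[
r(t):=T\big(2/(Vm(t))\big)^{1/D}\leq T,
\]
and \eqref{reg} gives $1/V(r(t))\leq m(t)/2$. For every $r>0$, the inequality $1-e^{-r\lambda}\leq r\lambda$ and the spectral theorem yield
\[
m(t)\leq r\,\sE(f_t,f_t)+\la f_t,P_rf_t\ra\leq\Lambda r\,\sE^J(f_t,f_t)+1/V(r).
\]
Taking $r=r(t)$, we get $-m'(t)/m(t)\geq1/(\Lambda r(t))$. This says that $r'(t)\geq1/(\Lambda D)$. Hence $r(s)\geq s/(\Lambda D)$, which is the required bound.
\qed

The last estimate says that the perturbed chain is likely to be in $B$ at time $T/D^3$. The entropy of $X_t$ may be infinite, so we use a truncated version of it.

\begin{proposition}\label{tight}
There exists $D_0\geq2$, depending only on $\Lambda$, such that if $D\geq D_0$, $s=T/D^3$ and $1-\psi(x)\leq1/160$, then
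\[
\bP^x(X_s\notin B)\leq1/10.
\]
\end{proposition}

\proof
Let $f_t=p^J_t(x,\cdot)$ and
\[
\Theta(t)=\sum_z\int_0^{f_t(z)}\log(1+Vy)\,dy,\qquad I(t)=\sE^J\big(f_t,\log(1+Vf_t)\big)\geq0.
\]
The map $t\mapsto f_t$ is $C^1$ with values in $\ell^1$, so $\Theta'=-I$. By Jensen's inequality and Proposition \ref{nash}, for $0<t\leq T$,
\begin{equation}\label{theta}
0\leq\Theta(t)\leq\sum_zf_t(z)\log(1+Vf_t(z))\leq\log(1+V\|f_t\|_2^2)\leq2D\log(\Lambda DT/t).
\end{equation}

For positive $\xi,\zeta$ we have $(\xi-\zeta)^2\leq\frac12(\xi+\zeta)(\xi-\zeta)(\log\xi-\log\zeta)$. We apply this to the values of $f_t+1/V$ at pairs of points. The Cauchy-Schwarz inequality and Lemma \ref{cut}(a) then give
\[
\sE^J(f_t,\psi)^2\leq I(t)\,\Lambda\sum_z\Big(f_t(z)+\frac1V\Big)\Gamma(z)\leq\frac{2\Lambda D}{T}I(t).
\]
Split $(0,s]$ into the intervals $[2^{-j}s,2^{1-j}s]$, $j\geq1$. By the Cauchy-Schwarz inequality and \eqref{theta},
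\[
\int_0^s\sqrt{I(t)}\,dt\leq\sum_{j\geq1}\sqrt{2^{-j}s\,\Theta(2^{-j}s)}\leq c_1\sqrt{sD\log(\Lambda D)},
\]
with $c_1$ an absolute constant. Since $\frac{d}{dt}\bE^x\psi(X_t)=-\sE^J(f_t,\psi)$, we obtain
\[
\bE^x[1-\psi(X_s)]\leq1-\psi(x)+c_1\sqrt{2\Lambda\log(\Lambda D)/D}.
\]
This is at most $1/80$ when $D$ is large enough. Markov's inequality finishes the proof.
\qed

\section{Comparison theorem}

This section does not use the group structure.

\begin{theorem}\label{comp}
Let $J_0$ and $J$ be symmetric nonnegative kernels with bounded row sums on a countable set $S$. Suppose $\Lambda^{-1}J_0\leq J\leq\Lambda J_0$, where $\Lambda\geq1$. If $f,g\geq0$ and $\|f\|_2=\|g\|_2=1$, then for every $t>0$,
\begin{equation}\label{compeq}
\la f,P^J_tg\ra\geq\la f,P^{J_0}_tg\ra^\Lambda.
\end{equation}
\end{theorem}

\proof
Suppose first that $S$ is finite and that $f$ and $g$ are strictly positive. Let $Z_0=\la f,P^{J_0}_tg\ra$ and $Z=\la f,P^J_tg\ra$. For $0\leq s\leq t$, define the positive functions
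\[
F_s=P^{J_0}_sf,\qquad H_s=P^{J_0}_{t-s}g,\qquad\nu_s=F_sH_s/Z_0,\qquad h_s=P^J_sf.
\]
Each $\nu_s$ is a probability vector. Set
\[
Q(s)=\sum_x\nu_s(x)\log\frac{h_s(x)}{\sqrt{\nu_s(x)}},
\]
and let $Q_0(s)$ be the same expression with $F_s$ in place of $h_s$. We will show that
\begin{equation}\label{QQ}
Q'(s)\geq\Lambda Q_0'(s).
\end{equation}

Fix $s$ and drop it from the notation. For $x,y\in S$ put
\[
q=\sqrt{\nu(x)\nu(y)},\qquad b=\frac12\log\frac{F(y)H(x)}{F(x)H(y)},\qquad
\xi=\log\frac{h(y)\sqrt{\nu(x)}}{h(x)\sqrt{\nu(y)}}.
\]
Then $q$ is symmetric in $(x,y)$, while $b$ and $\xi$ are antisymmetric. We have
\[
\partial_s\nu(x)=\frac1{Z_0}\sum_yJ_0(x,y)[F(y)H(x)-F(x)H(y)]=2\sum_yJ_0\,q\sinh b.
\]
By antisymmetry,
\[
\sum_x\partial_s\nu(x)\log\frac{h(x)}{\sqrt{\nu(x)}}=-\sum_{x,y}J_0\,q\,\xi\sinh b.
\]
Write $\chi(\xi)=\cosh\xi-1$. Symmetrizing in $(x,y)$, we also get
\[
\sum_x\nu(x)\frac{\partial_sh(x)}{h(x)}=\sum_{x,y}J\,[qe^\xi-\nu(x)]=\sum_{x,y}J\,q\,\chi(\xi)-\sE^J(\sqrt\nu,\sqrt\nu).
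\]
Since $\sum_x\partial_s\nu(x)=0$, these two identities give
\[
Q'=\sum_{x,y}q\,[J\chi(\xi)-J_0\,\xi\sinh b]-\sE^J(\sqrt\nu,\sqrt\nu).
\]
When $J=J_0$ we have $h=F$ and $\xi=b$. Hence
\[
Q_0'=\sum_{x,y}q\,J_0[\chi(b)-b\sinh b]-\sE^{J_0}(\sqrt\nu,\sqrt\nu).
\]
The power series of $\chi$ shows that $\chi(\xi)\geq\Lambda^2\chi(\xi/\Lambda)$. So, by convexity,
\[
\Lambda^{-1}\chi(\xi)-\xi\sinh b\geq\Lambda\Big[\chi(\xi/\Lambda)-\frac\xi\Lambda\sinh b\Big]\geq\Lambda[\chi(b)-b\sinh b].
\]
Using $J\geq\Lambda^{-1}J_0$ in the first term of $Q'$ and $J\leq\Lambda J_0$ in the second, we obtain \eqref{QQ}.

We now evaluate the endpoints. Let
\[
R=\frac12\sum_x\nu_0\log\frac{\nu_0}{f^2}+\frac12\sum_x\nu_t\log\frac{\nu_t}{g^2}.
\]
Because $f^2$ and $g^2$ are probability vectors, $R\geq0$. By Jensen's inequality,
\[
Q(t)-Q(0)=\sum_x\nu_t\log\frac{h_tg}{\nu_t}+R\leq\log Z+R.
\]
Since $F_tg/\nu_t=Z_0$, the same identity gives $Q_0(t)-Q_0(0)=\log Z_0+R$. Integrating \eqref{QQ}, we find
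\[
\log Z\geq\Lambda\log Z_0+(\Lambda-1)R\geq\Lambda\log Z_0.
\]

In the general case, take finite sets $S_n\uparrow S$ and set both kernels equal to zero outside $S_n\times S_n$. The resulting generators are uniformly bounded on $\ell^2(S)$ and converge on each point mass. They therefore converge strongly, and so do their semigroups. Choose unit vectors $f_n\to f$ and $g_n\to g$ that are positive on $S_n$ and zero elsewhere. Applying the finite case and letting $n\to\infty$ proves \eqref{compeq}.
\qed

\begin{remark}
Taking point masses for $f$ and $g$, and exchanging the roles of the kernels, gives
\[
p^{J_0}_t(x,y)^\Lambda\leq p^J_t(x,y)\leq p^{J_0}_t(x,y)^{1/\Lambda}.
\]
Below we use \eqref{compeq} with functions that are spread over about $V(T)$ points. The powers of $V(T)$ then cancel.
\end{remark}

\section{Proof of the Liouville theorem}

\longproof{of Theorem \ref{main}}
Let $J$ satisfy Assumption \ref{ass}(b), and suppose that $u$ is a non-constant bounded harmonic function. We may assume that $\inf u=0$ and $\sup u=1$. Fix $x$ and $y$ with $u(x)\leq1/40$ and $u(y)\geq39/40$, and let
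\[
A_0=\{u\leq1/4\},\qquad A_1=\{u\geq3/4\}.
\]
Since $u(X_t)$ is a martingale, Markov's inequality gives
\begin{equation}\label{phase}
\bP^x(X_t\notin A_0)\leq1/10,\qquad\bP^y(X_t\notin A_1)\leq1/10,\qquad t\geq0.
\end{equation}
The function $W(t)=\bE^xu(X_t)^2$ is non-decreasing with values in $[0,1]$. We will show that it must increase by a definite amount around each regular time.

Let $D\geq D_0$, and let $T$ be a $D$-regular time with
\begin{equation}\label{large}
(C_x+C_y)D/T\leq1/160.
\end{equation}
Take $V$ and $B$ as in Section 3. Put $s=T/D^3$ and $K=2(\Lambda D^4)^D$, and define
\[
f=p^J_s(x,\cdot)1_{A_0\cap B},\qquad E=A_1\cap B.
\]
By \eqref{phase}, Lemma \ref{cut}(c) and Proposition \ref{tight}, we have $\|f\|_1\geq1/2$ and $\bP^y(X_s\in E)\geq1/2$. Now use the Cauchy-Schwarz inequality, the bound $|B|\leq2V$ and Proposition \ref{nash}. They give
\begin{equation}\label{sizes}
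\frac1{8V}\leq\|f\|_2^2\leq\frac KV,\qquad|E|\geq\frac V{4K}.
\end{equation}
By Lemma \ref{cut}(b) and \eqref{sizes},
\[
\frac{\la f,P_T1_E\ra}{\|f\|_2\|1_E\|_2}\geq\frac{\|f\|_1\,|E|^{1/2}}{2V\|f\|_2}\geq\frac1{8K}.
\]
Also $\|f\|_2\|1_E\|_2\geq(32K)^{-1/2}\geq1/(8K)$. Theorem \ref{comp} therefore yields
\[
\bP^x(X_s\in A_0,\ X_{s+T}\in A_1)\geq\la f,P^J_T1_E\ra\geq(8K)^{-\Lambda-1}.
\]
The left side is at most $4\,\bE^x[u(X_{s+T})-u(X_s)]^2=4[W(s+T)-W(s)]$. Hence
\begin{equation}\label{gain}
W(2T)-W(T/D^3)\geq\tfrac14(8K)^{-\Lambda-1}\geq\exp(-c_1D\log D),
\end{equation}
where $c_1$ depends only on $\Lambda$.

It remains to choose the scales. The sequence $\mu^{*2m}(e)$ is non-increasing. A Poisson variable with mean $N$ is even and at most $2N$ with probability tending to $1/2$. So $\mu_N(e)\geq\frac14\mu^{*2N}(e)$ for large integers $N$. Let $N\to\infty$ along a sequence realizing \eqref{cond}, and put
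\[
n=\log N,\qquad D=\max\{D_0,\,4n^{-1}\log V(N)\}.
\]
Then $D=o(\log n/\log\log n)$, and therefore
\begin{equation}\label{small}
D\log D=o(\log n).
\end{equation}
For large $N$, condition \eqref{large} holds for every $T\geq e^{n/2}$. By Lemma \ref{many}, inequality \eqref{gain} holds with $T=e^\tau$ for a set of $\tau$ of measure at least $n/4$. Integrating in $\tau$,
\[
\frac n4\exp(-c_1D\log D)\leq\int_\bR\big[W(2e^\tau)-W(e^\tau/D^3)\big]\,d\tau\leq\log(2D^3).
\]
This contradicts \eqref{small} when $N$ is large.
\qed

To apply the theorem we convert moments into return probabilities.

\begin{lemma}\label{mom}
Suppose $G$ has polynomial growth and $\mu$ is symmetric and satisfies $(M_\beta)$, where $0\leq\beta\leq1$. Then for all large $n$,
\[
\mu^{*2n}(e)\geq\exp\big(-c_1\log n\,(\log\log n)^\beta\big).
\]
\end{lemma}

\proof
Define $R$ by $\log R=3\delta^{-1}\log n\,(\log\log n)^\beta$. The weight in $(M_\beta)$ is increasing in $|x|$, and at $|x|=R$ it exceeds $n^2$ when $n$ is large. So $\mu\{|x|>R\}\leq c_2n^{-2}$, and therefore $\mu^{*n}\{|x|\leq nR\}\geq1/2$ for large $n$. By the Cauchy-Schwarz inequality,
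\[
\mu^{*2n}(e)=\|\mu^{*n}\|_2^2\geq\frac1{4v(nR)}.
\]
Polynomial growth gives the result.
\qed

\longproof{of Corollary \ref{cor}}
When $\beta<1$, the bound of Lemma \ref{mom} implies \eqref{cond}.
\qed

\section{Two examples}

Both examples use a walk with two kinds of jumps, arranged so that the current position reveals how fast each kind is occurring. Speeding up one kind produces a second walk, which eventually lives in a different part of the group. The following lemma joins the two walks into one chain.

In this section we allow $\mu$ to be any finite measure. Dividing $\mu$ and $J$ by the total mass of $\mu$ changes neither the harmonic functions nor the moment conditions.

\begin{lemma}\label{glue}
Let $\mu$ and $\mu'$ be finite symmetric measures on $G$ with $\mu\leq\mu'\leq\Lambda\mu$, and let $A\subset G$. Suppose that almost surely the $\mu$-walk started at $e$ is in $A$ at all large times, and the $\mu'$-walk started at $e$ is in $A^c$ at all large times. Put
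\[
J(x,y)=\begin{cases}\mu'(x^{-1}y),& x,y\in A^c,\\ \mu(x^{-1}y),&\mbox{otherwise.}\end{cases}
\]
Then $J$ satisfies Assumption \ref{ass}(b), and $\sL^J$ has a non-constant bounded harmonic function.
\end{lemma}

\proof
The first claim is clear. By the Markov property at a large fixed time, there is $x_1\in A$ from which the $\mu$-walk never leaves $A$ with probability at least $3/4$. In the same way there is $x_2\in A^c$ from which the $\mu'$-walk never leaves $A^c$ with probability at least $3/4$.

At points of $A$, the chain $X$ has the rates of the $\mu$-walk. At points of $A^c$, it is obtained from the $\mu'$-walk by suppressing some of the jumps into $A$. Hence
\[
u(x)=\bP^x(X_t\in A\mbox{ for all large }t)
\]
satisfies $u(x_1)\geq3/4$ and $u(x_2)\leq1/4$. The Markov property gives $P^J_tu=u$, so $u$ is harmonic.
\qed

We now describe the walks. Given $\Lambda>1$, let $q=\min\{\Lambda,2\}^{1/5}$ and $t_k=q^k$. Choose $\epsilon\in(0,1)$ with $qe^{-\epsilon q^2}>1$, and then $\eta>0$ with
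\begin{equation}\label{par}
\epsilon/q+2\eta<\epsilon<\epsilon qe^{-\epsilon q^2}-2\eta.
\end{equation}
Let $M_k=\lceil a\log k\rceil$, where $a\geq4/\eta$ is a large constant to be fixed in the next proof.

Consider a family of symbols $\sigma$. Each has a \emph{level} $k(\sigma)\geq2$, a \emph{type} in $\{0,1,2\}$, and a \emph{value} $\bar\sigma\in G$. For $k\geq2$ and $i\in\{1,2\}$ there are exactly $M_k$ symbols of level $k$ and type $i$. We call them the block $(k,i)$. Each level has at most one symbol of type $0$. Let
\[
\mu=\sum_\sigma\frac{\epsilon}{2t_{k(\sigma)}}\big(\delta_{\bar\sigma}+\delta_{\bar\sigma^{-1}}\big),
\]
and let $\mu'$ be the same sum with the terms of type $2$ multiplied by $q^5$. These measures are finite and symmetric, and $\mu\leq\mu'\leq\Lambda\mu$.

We write $Y_t$ for either walk started at $e$, and construct it as follows. A symbol $\sigma$ of level $k$ and type $i$ rings at the times of a Poisson process of rate $\epsilon\theta_i/t_k$, independently of the other symbols. At each ring, the position is multiplied on the right by $\bar\sigma^{\pm1}$, with a fair random sign. Here $\theta_0=\theta_1=1$, while $\theta_2=1$ for the $\mu$-walk and $\theta_2=q^5\leq2$ for the $\mu'$-walk.

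Let $N_{k,i}(t)$ be the number of rings in block $(k,i)$ up to time $t$. Let $U_{k,i}(t)$ be the number of symbols in that block which have rung exactly once by time $t$.

\begin{proposition}\label{clock}
The constant $a$ can be chosen, depending only on $q,\epsilon,\eta$, so that the following holds. Suppose there are functions $w_{k,i}:G\to[0,\infty)$ such that for each of the two walks, almost surely, for all large $k$,
\begin{equation}\label{read}
U_{k,i}(t)-\eta M_k\leq w_{k,i}(Y_t)\leq N_{k,i}(t)+\eta M_k,\qquad t\leq t_{k+2},\ i=1,2.
\end{equation}
Then there is a set $A$ satisfying the hypothesis of Lemma \ref{glue}.
\end{proposition}

\proof
The variable $N_{k,i}(t_{k-1}/\theta_i)$ is Poisson with mean $\epsilon M_k/q$. Let $U^*_{k,i}$ count the symbols of the block that ring exactly once in $[0,t_{k+1}/\theta_i]$ and do not ring in $(t_{k+1}/\theta_i,t_{k+2}/\theta_i]$. This variable is binomial with parameters $M_k$ and $\epsilon qe^{-\epsilon q^2}$. Moreover $U_{k,i}(t)\geq U^*_{k,i}$ when $t_{k+1}\leq\theta_it\leq t_{k+2}$.

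By Chernoff's bound, each of these two variables differs from its mean by more than $\eta M_k$ with probability at most $2e^{-c_1M_k}$. Here $c_1$ depends only on $q,\epsilon,\eta$. Take $a\geq2/c_1$. By the Borel-Cantelli lemma, \eqref{par} and \eqref{read}, almost surely for all large $k$,
\begin{align*}
w_{k,i}(Y_t)&<\epsilon M_k\qquad\mbox{if }\theta_it\leq t_{k-1},\\
w_{k,i}(Y_t)&>\epsilon M_k\qquad\mbox{if }t_{k+1}\leq\theta_it\leq t_{k+2}.
\end{align*}

Define
\[
\kappa_i(x)=\sup\{k:w_{k,i}(x)\geq\epsilon M_k\},
\]
with $\sup\emptyset=0$. If $t$ is large and $t_n\leq\theta_it<t_{n+1}$, the last two inequalities show that $n-1\leq\kappa_i(Y_t)\leq n+1$. So for large $t$, the difference $\kappa_2(Y_t)-\kappa_1(Y_t)$ is at most $2$ for the $\mu$-walk and at least $3$ for the $\mu'$-walk. We take $A=\{\kappa_2\leq\kappa_1+2\}$.
\qed

It remains to choose the values of the symbols so that \eqref{read} holds. On $\bZ$ we use digits.

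\longproof{of Theorem \ref{exZ}}
We use no symbols of type $0$. Number the symbols $m=0,1,2,\dots$ in order of increasing level. Give symbol $m$ the value $b^m$, where $b>2$ is an integer with $16/(b-2)\leq\eta/4$. Since $\mu(1)>0$, the support of $\mu$ generates $\bZ$. Let $\|y\|$ be the distance from $y\in\bR$ to $\bZ$, and define
\[
w_{k,i}(x)=\sum_{m\in\,{\rm block}\,(k,i)}b\,\|x/b^{m+1}\|.
\]

Let $R_m(t)$ be the number of rings of symbol $m$ up to time $t$. Then $Y_t=\sum_mn_mb^m$, where $|n_m|\leq R_m(t)$, and $|n_m|=1$ if $R_m(t)=1$. Modulo $1$,
\[
\frac{Y_t}{b^{m+1}}\equiv\frac1b\Big(n_m+\sum_{l=1}^mn_{m-l}b^{-l}\Big).
\]
Also $1_{\{R_m(t)=1\}}\leq b\|n_m/b\|\leq R_m(t)$. Hence \eqref{read} holds provided that
\[
E_{k,i}:=\sum_{m\in\,{\rm block}\,(k,i)}\ \sum_{l=1}^mb^{-l}R_{m-l}(t_{k+2})\leq\eta M_k.
\]

If symbol $m$ has level $k$, then symbol $m-l$ has level at least $k-l$. So $\bE R_{m-l}(t_{k+2})\leq2\epsilon q^{l+2}\leq2^{l+3}$, and
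\[
\bE E_{k,i}\leq16M_k/(b-2)\leq\eta M_k/4.
\]
The variable $E_{k,i}$ is a linear combination of independent Poisson variables with coefficients in $[0,1]$. Since $e^y-1\leq2y$ on $[0,1]$, we have $\bE\exp(E_{k,i})\leq\exp(2\,\bE E_{k,i})$. Therefore
\[
\bP(E_{k,i}>\eta M_k)\leq e^{-\eta M_k/2}\leq k^{-2}.
\]
The Borel-Cantelli lemma gives \eqref{read}. Proposition \ref{clock} and Lemma \ref{glue} now provide $J$ and the harmonic function.

There are at most $c_1k\log k$ symbols of level at most $k$, so their values are at most $\exp(c_2k\log k)$. For large $k$, the weight in $(M_1)$ is at most $e^{\delta c_2k}$ at such values. The symbols of level $k$ have total mass $2\epsilon M_kq^{-k}$. Hence $(M_1)$ holds with any $\delta<c_2^{-1}\log q$. The bound on the return probability follows from Lemma \ref{mom}.
\qed

On a general group we choose the values at random.

\longproof{of Theorem \ref{exG}}
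Give each level one symbol of type $0$, and choose the values of these symbols so that they generate $G$. If $G$ is finitely generated, take them from the fixed finite generating set. Choose finite sets $F_k\subset G$ with
\[
|F_k|\geq\exp(k^2t_k).
\]
Let the values of the remaining symbols be independent, with those of level $k$ uniformly distributed on $F_k$.

A \emph{word} is a finite sequence of symbols, each with exponent $\pm1$. Its value is the corresponding product in $G$. Call a level $k$ \emph{bad} if some word with value $e$ has the following three properties:
\begin{enumerate}[(i)]
\item its length is at most $2kt_k$;
\item all its symbols have level at most $2k$;
\item some symbol from block $(k,1)$ or $(k,2)$ occurs in it exactly once.
\end{enumerate}
At most $\exp(c_1kt_k\log k)$ words satisfy (i) and (ii). Take a word satisfying (iii), and condition on the values of all symbols except the one occurring once. Exactly one element of $G$, as the value of that symbol, makes the product equal to $e$. So the word has value $e$ with probability at most $1/|F_k|$. By the Borel-Cantelli lemma, almost surely only finitely many levels are bad. We fix values for which this is so.

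Call a word \emph{$k$-admissible} if it has length at most $kt_k$ and satisfies (ii). Let $w_{k,i}(x)$ be the smallest number of occurrences of symbols from block $(k,i)$ in a $k$-admissible word with value $x$. Set $w_{k,i}(x)=0$ if there is no such word.

The total number of rings up to time $t_{k+2}$ is Poisson with mean at most $c_2t_k$. The probability that a symbol of level greater than $2k$ rings by that time is at most $c_3q^{-k}\log k$. By Chebyshev's inequality and the Borel-Cantelli lemma, almost surely for all large $k$, the word $\omega_t$ traced by the walk is $k$-admissible for every $t\leq t_{k+2}$. For such $k$ and $t$,
\[
w_{k,i}(Y_t)\leq N_{k,i}(t).
\]

Suppose in addition that $k$ is not bad, and let $\omega$ be any $k$-admissible word with value $Y_t$. The word $\omega\,\omega_t^{-1}$ has value $e$ and satisfies (i) and (ii), so it does not satisfy (iii). Every symbol of block $(k,i)$ that occurs exactly once in $\omega_t$ must therefore occur in $\omega$. This shows that
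\[
w_{k,i}(Y_t)\geq U_{k,i}(t).
\]
Thus \eqref{read} holds, and Proposition \ref{clock} and Lemma \ref{glue} prove the first assertion.

Under the growth assumption, we can take $F_k$ to be the ball of radius $c_4(k^2t_k)^{1/\gamma}$ about $e$. Then for $0<\alpha<\gamma$,
\[
\sum_x|x|^\alpha\mu(x)\leq c_5\sum_k\frac{M_k}{t_k}(k^2t_k)^{\alpha/\gamma}<\infty.
\]
\qed

\end{document}
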